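# Small Frequency Moments in Optimal Space, Without Random Order

Claude

*Autonomous unpublished manuscript*

## Abstract

Braverman, Viola, Woodruff and Yang showed that, for $0<p<2$, the frequency moment $F_p$ of a randomly ordered insertion-only stream can be $(1\pm\epsilon)$-approximated in $\widetilde O(\epsilon^{-2}+\log n)$ bits. We remove both the random-order hypothesis and the hidden logarithmic factors. For every fixed $0<p<2$, we give a one-pass algorithm for arbitrarily ordered streams that fails with probability $\delta$ and uses $O(\epsilon^{-2}\log(1/\delta)+\log n)$ bits. For $p\ne1$ this is optimal in all three parameters. For $1<p<2$, the best previous bound in arbitrary order was $O(\epsilon^{-2}\log n)$ at constant $\delta$. We also show that the result cannot extend to $p=2$, even in random order, where $\Omega(\epsilon^{-1}\log n)$ bits are necessary.

## 1 Introduction

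Many data sets are too large to store and must be summarized as they arrive. A streaming algorithm reads such data once and keeps only a short randomized summary.

The frequency moments are among the most studied statistics in this model. An insertion-only stream is a sequence of items from $[n]$. If item $x$ occurs $f_x$ times, then $F_p=\sum_x f_x^p$. The study of these quantities began with Alon, Matias and Szegedy [AMS96]. When deletions are allowed, a $(1\pm\epsilon)$-approximation for $0<p\le2$ takes $\Theta(\epsilon^{-2}\log n)$ bits [KNW10]. Without deletions, the classical lower bound for $p\neq1$ is only $\Omega(\epsilon^{-2}+\log n)$ [AMS96, Woo04].

Braverman, Viola, Woodruff and Yang [BVWY18] nearly matched this lower bound for $p<2$ when the order of the stream is uniformly random. Their algorithm uses
$$O\Big(\big(\epsilon^{-2}(\log\log n+\log\tfrac1\epsilon)^4+\log n\big)\log\tfrac1\delta\Big)$$
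bits. Jayaram and Woodruff [JW19] obtained $\widetilde O(\epsilon^{-2}+\log n)$ bits in arbitrary order for $p<1$, and left the range $1<p\le2$ open. Braverman and Zamir [BZ25] then proved that $F_2$ requires $\Omega(\epsilon^{-2}\log(\epsilon^2n))$ bits in arbitrary order; see [SWZ26] for the dependence on $\delta$. An early version of [BZ25] claimed the same bound for $1<p<2$, and an erratum withdrew that claim.

Two questions thus remain. Is random order needed for $1<p<2$? Does it give $O(\epsilon^{-2}+\log n)$ bits at $p=2$? We answer both in the negative.

### 1.1 Our Contribution

- For every fixed $0<p<2$, $O(\epsilon^{-2}\log(1/\delta)+\log n)$ bits suffice in **arbitrary order** (Theorem 8). No random oracle is used. The new range is $1<p<2$; the range $p<1$ follows quickly from known tools.
- For $p\ne1$ this bound is tight whenever $\epsilon$ is below a constant and $\epsilon^{-2}\log(1/\delta)\le n$ (Theorem 14). Together with [CCM16], this shows that at constant $\delta$ random order saves only a constant factor.
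- For $p=2$, random-order streams require $\Omega(\epsilon^{-1}\log n)$ bits (Theorem 15). At $\epsilon^{-2}=\log n$ this is $\Omega(\log^{3/2}n)$, which rules out $\widetilde O(\epsilon^{-2}+\log n)$.

We do not close the gap between $\epsilon^{-1}\log n$ and $\epsilon^{-2}\log n$ for $p=2$ in random order. We also do not optimize update time.

### 1.2 Our Techniques

As in [AKO11, BVWY18], we multiply the frequencies by heavy-tailed random scalings. Then $F_p$ is proportional to the expected number of large coordinates. We find these coordinates by sample-and-hold [EV02], which has been used for moments before (e.g., [JWZ24]). The difficulty is that holding an item costs $\log n$ bits for its name, and we can afford only $O(1)$ bits per sample. Hashed names have helped for $\ell_1$ heavy hitters [BDW16] and for finding a needle in a stochastic stream [BGL+24].

Our main new tool is a hierarchy of filters that shortens names under any order. To pass a level, a sampled update must see enough further occurrences of its item. It looks for them in the output of an earlier level, which is short enough for a short name to suffice. Sampled updates from one level also evict those waiting there, so levels with long names are almost always empty.

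The hierarchy gives mean squared error $O(N^{-2})$ in about $N^q$ bits, for some $q<2$. Since $q<2$, the multilevel Monte Carlo method [Gil08] combines these sketches at total cost $O(\epsilon^{-2})$. Following [Bła18], we use expander walks to obtain the dependence on $\delta$.

The lower bound for $p=2$ adds information across time scales, an idea from [BGW20, BZ25]. We apply it to the needle problem (see [BGL+24]) by means of a Hardy-type inequality.

### 1.3 Roadmap

Section 2 gives definitions, and Section 3 treats $p<1$. Section 4 derives the main theorem from a sketch that Section 5 constructs. Section 6 contains the lower bounds.

## 2 Preliminaries

**Definition 1 (Model).** The stream is nonempty, and its length is at most a known bound $m=n^{O(1)}$. An algorithm updates its state using only that state, the current item and fresh coins. Space is the worst-case length of the state between updates, including all stored random bits. Constants may depend on $p$.

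Throughout, $\delta\le1/3$. We assume $\epsilon^{-2}\log(1/\delta)\le n\log n$, since otherwise we can store $f$.

**Definition 2 ($p$-inverse scaling).** Let $1<p<2$. Let $R=n^{O(1)}$ be a large power of two, and let $g:[n]\to[R]$ be uniform and $\kappa$-wise independent, for an even constant $\kappa$. For a scale $\Lambda\ge1$ put
$$X_x=(R/g(x))^{1/p},\qquad z_x=X_xf_x/\Lambda,\qquad Y(f)=\sum_x\phi(z_x),$$
where $\phi(y)=\min\{1,(y-1)_+\}$. Write $c_p=\int_1^2y^{-p}\,dy$.

This is a variant of the scaling in [BVWY18]. For all $y>0$,
$$\Pr[z_x\ge y]\le (f_x/\Lambda y)^p.\tag{1}$$

**Lemma 3.** *Suppose $\|f\|_p\le\Lambda$, and let $H\ge8$.*

1. *$|\mathbb EY(f)-c_pF_p/\Lambda^p|\le n/R$.*
2. *With probability $1-O(H^{-\kappa})$, we have $\#\{x:z_x\ge y\}\le Hy^{-p}$ for all $y\in(0,1]$. Moreover, $\mathbb E[Y^2\mathbf 1_{Y>H}]=O(H^{2-\kappa})$.*
3. *If $0\le f'\le f$ and $\|f-f'\|_p\le\eta\Lambda$ with $\eta\le1$, then $\mathbb E(Y(f)-Y(f'))^2=O(\eta^p+n^2/R^2)$.*

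The proof is in Appendix A. We use two published results.

**Theorem 4 ([Bła18]).** *The number of distinct items in a stream over $[n]$ can be $(1\pm\epsilon)$-approximated with probability $1-\delta$ in $O(\epsilon^{-2}\log(1/\delta)+\log n)$ bits.*

**Lemma 5 (Expander Chernoff bound; see [Hea08]).** *From $d+O(t)$ random bits one can generate seeds $\sigma_1,\dots,\sigma_t\in\{0,1\}^d$ such that, for every $G:\{0,1\}^d\to[0,1]$,*
$$\Pr\Big[\Big|\tfrac1t\sum_iG(\sigma_i)-\mathbb EG\Big|>\xi\Big]\le2e^{-\Omega(\xi^2t)}.$$

By Hoeffding's inequality, the bound persists, with $4$ in place of $2$, if each evaluation of $G$ also uses independent fresh coins.

## 3 A Simple Algorithm for $p<1$

We combine Cohen's reduction to distinct counting [Coh17] with Theorem 4.

**Theorem 6.** *For $0<p<1$, $F_p$ can be $(1\pm\epsilon)$-approximated with probability $1-\delta$ in $O(\epsilon^{-2}\log(1/\delta)+\log n)$ bits.*

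**Proof.** Let $k=C\epsilon^{-2}\log(1/\delta)$ for a large constant $C$, and let $D=n^{O(1)}$ be large. On each update to $x$, emit each pair $(x,i)$, $i\in[D]$, independently with probability $1-\exp(-(k/i)^{1/p})$.

The number of distinct emitted pairs is a sum of independent indicators. An item with $f_x\ge1$ contributes $\sum_{i\le D}(1-e^{-f_x(k/i)^{1/p}})$ to its mean. This sum is within $2$ of
$$\int_0^\infty\big(1-e^{-f_x(k/y)^{1/p}}\big)\,dy=\Gamma(1-p)\,kf_x^p.$$
Indeed, the integrand is decreasing and at most $1$, and the tail beyond $D$ is $O(mk^{1/p}D^{1-1/p})\le1$.

By the Chernoff bound, the number of distinct pairs is $(1\pm\epsilon/3)\Gamma(1-p)kF_p$ with probability $1-\delta/2$. Estimate it by Theorem 4. ∎

## 4 A Framework for $F_p$ Estimation

In this section and the next, $1<p<2$. The framework needs one component, which we construct in Section 5.

**Theorem 7.** *There are constants $q\in(1,2)$, $\lambda>0$ and $N_0$ with the following property. For $N_0\le N\le n^{O(1)}$ and $1\le\Lambda\le n^{O(1)}$, there is a routine $\mathtt{Sketch}(N,\Lambda)$ that uses fresh coins and an $O(\log n)$-bit random seed containing $g$, and satisfies:*

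1. *Its output $\widehat Y$ lies in $[0,N]$ and never decreases as the stream is read.*
2. *If $\|f\|_p\le\Lambda$, then $\mathbb E(\widehat Y-Y(f))^2=O(N^{-2})$.*
3. *For every stream, seed and time, its state apart from the seed has a self-delimiting encoding whose length $S$ satisfies $\mathbb Ee^{\lambda S}\le\exp(O(N^q\log^2N))$.*

Let $C$ and $N_*$ be large constants. Put $N_j=2^jN_0$, and let $J$ be least with $N_J\ge C/\epsilon$. Set
$$k_j=\lceil C\epsilon^{-2}N_j^{-1-q/2}\rceil\qquad(0\le j\le J).$$
Take $R\ge n(N_J+N_*)^2$.

> **Algorithm 1.**
>
> *Tracker.* Start with $\Lambda^*=4$. In each epoch, run $\Theta(\log(n/\delta))$ copies of $\mathtt{Sketch}(N_*,\Lambda^*)$, with new seeds from Lemma 5. When their average exceeds $c_p8^{-p}$, discard them, double $\Lambda^*$ and begin a new epoch.
>
> *Seeds.* Form $\Theta(\log(1/\delta))$ groups, with $O(\log n)$-bit group seeds from Lemma 5. Each group seed generates pairwise independent sketch seeds $\sigma_{j,i}$, for $0\le j\le J$ and $i\in[k_j]$.
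>
> *Sketches.* For every power of two $\Lambda\ge4$ and every seed $\sigma_{j,i}$, use $\mathtt{Sketch}(N_j,\Lambda)$ and, if $j\ge1$, $\mathtt{Sketch}(N_{j-1},\Lambda)$. A sketch with parameters $(N,\Lambda)$ is started once $\Lambda^*\ge\Lambda/N^2$, and is discarded once $\Lambda^*>\Lambda$.
>
> *Query.* Take $\Lambda=\Lambda^*$. Let $\Delta_{j,i}$ be the first output minus the second for seed $\sigma_{j,i}$, or just the first if $j=0$. Each group computes $Z=\sum_jk_j^{-1}\sum_i\Delta_{j,i}$. Return $\Lambda^p/c_p$ times the median of the values $Z$.

The algorithm aborts if $\Lambda^*>32m$ or if its memory exceeds the bound below.

**Theorem 8 (Main Theorem).** *Fix $0<p<2$. There is a one-pass algorithm that, on every insertion-only stream, outputs a value in $(1\pm\epsilon)F_p$ with probability at least $1-\delta$. It uses*
$$O\big(\epsilon^{-2}\log(1/\delta)+\log n\big)$$
*bits in the worst case.*

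**Proof.** Theorem 6 covers $p<1$, and a counter covers $p=1$. For $1<p<2$ we analyze Algorithm 1.

*The tracker.* We claim that, with probability $1-\delta/3$:

- (a) the prefix read so far always has $\ell_p$ norm at most $\Lambda^*$;
- (b) the final $\Lambda^*$ is at most $32\|f\|_p$.

Condition on the start of an epoch, and imagine that its sketches run to the end of the stream. Consider the first time, if any, at which their input has norm at least $\Lambda^*/4$. That norm is at most $\Lambda^*/4+1\le\Lambda^*/2$. By Lemma 3 and Theorem 7, each sketch then has mean at least $c_p4^{-p}-O(1/N_*)$. By Lemma 5, the epoch has ended by this time, except with probability $\delta/\mathrm{poly}(n)$. So every epoch has norm at most half its scale, and the triangle inequality gives (a).

If $\Lambda^*\ge16\|f\|_p$, each sketch has mean at most $c_p16^{-p}+O(1/N_*)$ at the end of the stream. Outputs never decrease, so this epoch never ends, except with probability $\delta/\mathrm{poly}(n)$. A union bound over the $O(\log n)$ epochs proves the claim.

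*Accuracy.* The tracker is independent of the other sketches. Fix a run of it satisfying (a) and (b), with final scale $\Lambda$. By (a), a sketch with parameters $(N,\Lambda)$ misses a prefix of norm at most $\Lambda/N^2$. By Lemma 3(3) and Theorem 7(2), its output has mean squared distance $O(N^{-2})$ from $Y(f)$.

The two sketches in $\Delta_{j,i}$ share $g$, so $\mathbb E\Delta_{j,i}^2=O(N_j^{-2})$ for $j\ge1$. The same holds for $j=0$, since $N_0$ is a constant. Within a group the $\Delta_{j,i}$ are pairwise independent, and their expectations telescope. Hence
$$\Big|\mathbb EZ-\frac{c_pF_p}{\Lambda^p}\Big|=O(\epsilon/C),\qquad \operatorname{Var}Z=O\Big(\frac{\epsilon^2}{C}\sum_jN_j^{q/2-1}\Big)=O(\epsilon^2/C).$$
By (b), $c_pF_p/\Lambda^p=\Omega(1)$. So each group is accurate with probability $9/10$, by Chebyshev's inequality. By Lemma 5, the median is accurate with probability $1-\delta/3$.

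*Space.* The stored seeds take $O(\log(n/\delta))$ bits. For each $j$, only $O(\log N_j)$ scales are active at any time. Since $q<2$,
$$\sum_jk_jN_j^q\log^3N_j=O\Big(\epsilon^{-2}\sum_jN_j^{q/2-1}\log^3N_j+N_J^q\log^3N_J\Big)=O(\epsilon^{-2}).$$
Given the seeds and the tracker's run, the sketches are independent. By Theorem 7(3) and Markov's inequality, their total length at a fixed time is $O(\epsilon^{-2}\log(1/\delta)+\log(n/\delta))$, except with probability $\delta/\mathrm{poly}(n)$.

The same argument, conditioned on the start of an epoch, bounds the tracker's sketches by $O(\log(n/\delta))$ bits. A union bound over times and epochs shows that the memory limit is exceeded with probability at most $\delta/3$. ∎

## 5 A Sketch With a Known Scale

### 5.1 High Level Idea

We split the scaled stream into tiny *atoms*, which descend through a sequence of levels. An atom waits at level $l$ until it has seen about $\theta_l$ more weight of its item. Atoms arriving at level $l$ are sampled at rate $\nu_l$ per unit weight, and each sampled atom emits a *tick*. Ticks evict atoms waiting at level $l$. They are also what waiting atoms count, $K$ levels further down.

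Only about $\theta_{l+1}^{1-p}$ weight reaches level $l$, and each eviction costs a heavy item about $\theta_l$. The product is small because $p<2$. An atom needs to be stored only if it will tick at a lower level, which is much rarer than an eviction.

### 5.2 The Algorithm

Since $1<p<2$, we can fix constants $u,\tau,q$ with
$$\frac2p<u<\tau<\frac1{p-1},\qquad \max\{1+(p-1)\tau,\ 2-(2-p)\tau,\ 2+u-\tau\}<q<2.$$
Let $a=3/(2-p)$. Choose $\rho\in(0,1)$ so small that
$$2\rho\le pu-2,\qquad 1+(p-1)\tau+(3a+8)\rho\le q.\tag{2}$$
Take $\kappa\ge6/\rho$ in Definition 2. For $l\ge0$ define
$$H=N^\rho,\quad b=\lceil N^q\rceil,\quad r_l=H^{3(1+1/a)^l},\quad \nu_l=Nr_l,\quad \theta_l=N^{-\tau}r_l^{-a}.$$
Since $N\le r_l^{O(1)}$, there is a constant $K\ge1$ such that
$$\nu_{l+K}\theta_l^2\ge HN^ur_l\qquad\text{for all }l.\tag{3}$$
The constant $N_0$ is chosen last and is large. In particular, $r_{l+1}\ge2r_l$ and $\theta_{l+1}\le\theta_l/5$.

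Let $L\ge1$ be least with $r_L^{p-1}\ge mR$, and put $\omega=1/\nu_{L+K}$. Then $\log r_{L+K}=O(\log n)$ and $\omega\le\min\{\theta_L,1/(mN)\}$.

An update to $x$ creates $\lfloor X_x/(\Lambda\omega)\rfloor$ atoms of item $x$, each of weight $\omega$. They are fed in one per *step*. Each atom is independently *marked* for each level $l\in\{0,\dots,L+K\}$ with probability $\omega\nu_l$.

> **Algorithm 2: one step of the filter.** The new atom arrives at level $L+K$. Process the levels $l=L+K,\dots,0$ in turn. At each level, handle the arrivals in order of creation. An arrival marked for $l$ emits an *$l$-tick* carrying its item. An atom that leaves level $l$ arrives at level $l-1$ in the same step.
>
> - **If $l>L$:** each arrival leaves at once.
> - **If $1\le l\le L$:** each arrival draws a uniform color in $[b]$. If it ticks, it kills all atoms of that color waiting at level $l$. It then waits, with counter $0$. After all arrivals, each waiting atom adds to its counter the number of $(l+K)$-ticks of its item in this step. It leaves if its counter is at least $\theta_l\nu_{l+K}$.
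> - **If $l=0$:** a $0$-tick adds its item to a *list*, with counter $0$, unless the item is present or the list has $b$ entries. Arriving atoms are then discarded. Each entry adds to its counter the number of $K$-ticks of its item in this step, up to a cap of $\lceil2\nu_K\rceil$.
>
> The filter's value is $\sum_{\text{entries}}\phi(\text{counter}/\nu_K)$.

We call this the *ideal* filter. The implementation differs in two ways.

1. At level $l$ it stores only atoms marked for some lower level. The other atoms never tick again, so this changes no tick and no output.
2. It uses a pairwise independent hash $h$ from $[n]$ to strings of $O(\log n)$ bits. On arrival at level $l$, an atom's name is cut to the first $\lceil B\log_2r_l\rceil$ bits of $h(x)$, for a large constant $B$. All comparisons at level $l$ use that many bits.

The routine $\mathtt{Sketch}$ has seed $(g,h)$. It runs $\Theta(\log N)$ filters with this seed and independent coins, and outputs the minimum of $H$ and their median value. Theorem 7(1) is immediate.

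In both versions of the filter, the arrivals at level $l$ are determined by the seed and by the marks and colors of higher levels. We may therefore reveal an atom's mark for level $l$ only when it arrives there.

### 5.3 Accuracy of the Ideal Filter

Call $z$ *regular* if $\max_xz_x\le N^u$ and $\#\{x:z_x\ge y\}\le Hy^{-p}$ for all $y\in(0,1]$. Rounding to atoms preserves regularity and changes $Y$ by at most $m\omega\le1/N$. In this subsection, $z$ is the rounded vector and is fixed and regular.

Call $x$ *heavy* if $z_x\ge1/4$. There are at most $16H$ heavy items. Let $M_l$ be the total weight that ever arrives at level $l$.

**Lemma 9.** *$\mathbb EM_l=O(H\theta_{l+1}^{1-p}+HN^u)$. Items with $z_x\le1$ contribute only $O(H\theta_{l+1}^{1-p})$.*

**Proof.** For $l\ge L$, the total weight is at most $mR\le\theta_{l+1}^{1-p}$.

Let $l<L$ and $\theta=\theta_{l+1}$. An atom of $x$ can leave level $l+1$ only if at least $\theta\nu_{l+1+K}$ atoms of $x$ are marked for level $l+1+K$. By Markov's inequality this has probability at most $z_x/\theta$. By regularity,
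$$\sum_{z_x\le1}z_x\min\{1,z_x/\theta\}\le2H\int_0^1\min\{1,y/\theta\}\,y^{-p}\,dy=O(H\theta^{1-p}).$$
The remaining items have total weight at most $HN^u$. ∎

Let $A_l(x,t)$ be the weight of $x$ that has arrived at level $l$ by the end of step $t$. Let $T_l(x,t)$ be the number of $l$-ticks of $x$ by then, divided by $\nu_l$. Let $\mathcal G$ be the event that
$$|T_{l+K}(x,t)-A_{l+K}(x,t)|\le\theta_l\quad\text{for all heavy }x,\text{ all }t,\text{ and }0\le l\le L.$$
For fixed $x$ and $l$, Kolmogorov's maximal inequality bounds the failure probability by $z_x/(\nu_{l+K}\theta_l^2)$. Hence (3) gives
$$\Pr[\neg\mathcal G]\le\sum_l16/r_l=O(1/H).$$

**Lemma 10.** *Let $x$ be heavy. On $\mathcal G$, the weight of $x$ waiting at levels $\ge l$ is at most $5\theta_l$ at the end of every step. Moreover, the total killed weight $D_x$ of $x$ satisfies $\mathbb E[D_x\mathbf 1_{\mathcal G}]=O(1/(NH^2))$.*

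**Proof.** Let $W_l$ be the largest weight of $x$ waiting at level $l$ at the end of a step. Suppose it is attained at step $t$, and that the longest-waiting of these atoms arrived in step $t'$. That atom has not left, so
$$T_{l+K}(x,t)-T_{l+K}(x,t'-1)<\theta_l.$$
On $\mathcal G$, less than $3\theta_l$ weight of $x$ therefore arrived at level $l+K$ during steps $t',\dots,t$.

Each atom counted in $W_l$ either belongs to this weight or was waiting above level $l$ at the end of step $t'-1$. Thus
$$W_l\le3\theta_l+\sum_{l'>l}W_{l'}.$$
Downward induction gives $W_l\le4\theta_l$, and summing gives the first claim.

It follows that, on $\mathcal G$, level $l$ holds at most $5\theta_l+\omega\le6\theta_l$ weight of $x$ at any moment within a step. Count only the kills made at moments when this bound holds. Given the past, an arrival at level $l$ ticks with probability $\omega\nu_l$ and has a uniform color. So it kills at most $6\theta_l\omega\nu_l/b$ counted weight in expectation.

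There are $M_l/\omega$ arrivals. By Lemma 9, the expected counted loss at level $l$ is at most
$$\frac{6\theta_l\nu_l\,\mathbb EM_l}{b}=O\Big(HN^{1-q-(2-p)\tau}\,r_l^{\,1-a+(a+1)(p-1)}+HN^{1-q+u-\tau}\,r_l^{\,1-a}\Big).$$
Both exponents of $N$ are below $-1$, by the choice of $q$. The exponents of $r_l$ are $p-3$ and $1-a$, which are also below $-1$. So the loss is $O(H/(Nr_l))$. Sum over $l$, using $r_0=H^3$. ∎

**Lemma 11.** *With probability at least $3/4$, the ideal filter's value is within $1/N$ of $\sum_x\phi(z_x)$.*

**Proof.** By Lemma 9 and (2), the expected number of items with a $0$-tick is at most
$$H+O(\nu_0H\theta_1^{1-p})=O(b/H).$$
So the list fills with probability $O(1/H)$. Assume it does not.

An item with $z_x<1/4$ has $\phi(z_x)=0$. It contributes to the filter's value only if more than $\nu_K$ of its atoms are marked for level $K$. This has probability at most
$$(ez_x)^{\nu_K}\le16z_x^2(e/4)^{\nu_K}.$$
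Regularity gives $\sum_{z_x<1/4}z_x^2=O(H)$. So with probability $1-O(1/H)$, no such item contributes.

Now let $x$ be heavy. Let $t_1$ be the final step, and let $t_0$ be the last step before the first $0$-tick of $x$. If there is no such tick, put $t_0=t_1$. The item contributes $\phi(\widehat z_x)$, where
$$\widehat z_x=T_K(x,t_1)-T_K(x,t_0).$$
On $\mathcal G$, Lemma 10 gives
$$z_x-D_x-5\theta_1\le A_K(x,t_1)\le z_x,\qquad A_K(x,t_0)\le A_0(x,t_0)+D_x+5\theta_1.$$
Therefore
$$|\widehat z_x-z_x|\le2D_x+A_0(x,t_0)+O(\theta_0).$$
Each arrival at level $0$ ticks with probability $\omega\nu_0$, so $\mathbb EA_0(x,t_0)\le1/\nu_0$. Both $1/\nu_0$ and $\theta_0$ are at most $1/(NH^3)$. Summing over the heavy items gives
$$\mathbb E\Big[\mathbf 1_{\mathcal G}\sum_{x\text{ heavy}}|\widehat z_x-z_x|\Big]=O\Big(\frac1{NH}\Big).$$
Since $\phi$ is $1$-Lipschitz, Markov's inequality finishes the proof. The total failure probability is $O(1/H)$. ∎

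### 5.4 Short Names Suffice

**Lemma 12.** *Fix a regular $z$. With probability $1-N^{-4}$, every implemented filter in the sketch has the same value as the ideal filter with the same coins.*

**Proof.** Consider the ideal runs. Let $I_l$ be the set of items that have an $(l+K)$-tick, or have an atom arriving at level $l$ with a mark for some level $\le l$. By Lemma 9,
$$\mathbb E|I_l|=O(\log N)\cdot\big(\nu_l\mathbb EM_l+\nu_{l+K}\mathbb EM_{l+K}\big)\le r_l^{O(1)},$$
with an exponent that does not depend on $B$. Hence $|I_l|\le r_l^{B/3}$ except with probability $r_l^{O(1)-B/3}$.

The ideal runs do not depend on $h$. So when this size bound holds, two members of $I_l$ share their level-$l$ name with probability at most $r_l^{-B/3}$. For large $B$, these probabilities sum over $l$ to at most $N^{-4}$.

If there is no such collision, induction over the operations shows that every comparison has the same outcome in both runs. ∎

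**Proof of Theorem 7(2).** By (1) and Lemma 3(2), $z$ is regular except with probability $N^{-pu}+O(N^{-4})$. A regular $z$ has $Y\le H$. Given regularity, Lemmas 11 and 12 and a Chernoff bound give $|\widehat Y-Y|\le2/N$ except with probability $2N^{-4}$.

We always have $(\widehat Y-Y)^2\le H^2+Y^2\mathbf 1_{Y>H}$. Thus, by (2),
$$\mathbb E(\widehat Y-Y)^2\le4N^{-2}+O\big(H^2(N^{-pu}+N^{-4})\big)+O(H^{2-\kappa})=O(N^{-2}).\qquad∎$$

### 5.5 Memory

The next lemma makes no assumption on the stream or the seed.

**Lemma 13.** *There is a constant $\lambda>0$ such that, at any fixed step, the length $S'$ of the records of one filter's stored atoms satisfies $\mathbb Ee^{\lambda S'}\le e^b$.*

**Proof.** Keep the records in order of creation. A record at level $l$ contains the level, color, name, counter and remaining marks. It has a self-delimiting encoding of $s_l=O(\log r_l)$ bits. Since $r_l/r_{l-1}=r_l^{1/(a+1)}$, we can choose $\lambda$ so that $e^{\lambda s_l}\le(r_l/r_{l-1})^{1/2}$ for all $l\ge1$. Put
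$$\pi_l=\omega\nu_l,\qquad \gamma_l=2(r_{l-1}/r_l)^{1/2}.$$
For large $N_0$, we have $\sum_l\gamma_l\le1/4$.

Imagine simulating all atoms, including those not stored. Let $V_l$ be the number waiting at level $l$. Their marks for lower levels have not been revealed. So, given the history, each is stored independently with probability at most $2\omega\nu_{l-1}$. Hence
$$\mathbb Ee^{\lambda S'}\le\mathbb E\exp\Big(\sum_{l=1}^L\gamma_l\pi_lV_l\Big).$$

For each color, count the arrivals of that color at level $l$ from the last ticking one onward, or all of them if none has ticked. Let $V_l'\ge V_l$ be the sum of these $b$ counts. It depends only on the coins of levels $\ge l$.

Condition on the higher levels and on the colors at level $l$. The $b$ counts are then independent. Each is dominated by a geometric variable $G\ge1$ with success probability $\pi_l$, and
$$\mathbb Ee^{\gamma_l\pi_lG}=\frac{\pi_l}{e^{-\gamma_l\pi_l}-1+\pi_l}\le\frac1{1-\gamma_l}\le e^{2\gamma_l}.$$
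Replace each $V_l$ by $V'_l$, and integrate out the levels in the order $1,2,\dots,L$. This gives $\mathbb Ee^{\lambda S'}\le\exp(2b\sum_l\gamma_l)\le e^b$. ∎

Each list takes $O(b\log N)$ bits, and the $O(\log N)$ filters are independent given the seed. This proves Theorem 7(3), and so completes the proof of Theorem 8.

## 6 Lower Bounds

### 6.1 Optimality for $p<2$

The following bound is essentially known [AMS96, Woo04, JW13]. We include a short proof, whose second half also covers random order.

**Theorem 14.** *Fix $p\in(0,2)\setminus\{1\}$, and let $\epsilon$ be below a small constant. Estimating $F_p$ with failure probability $\delta$ requires*
$$\Omega\big(\min\{n,\epsilon^{-2}\log(1/\delta)\}+\log n\big)$$
*bits. The $\Omega(\log n)$ term holds in random order.*

**Proof.** Suppose the algorithm uses $s$ bits.

For the first term, a constant number of repetitions lets us assume that $\delta$ is small. Let $k=\lfloor\min\{n/2,\,c\epsilon^{-2}\ln(1/\delta)\}\rfloor$ for a small constant $c$. Take a binary code of length $k$, size $2^{\Omega(k)}$ and distance at least $k/4$.

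For a codeword $v$ and a string $w\in\{0,1\}^k$, stream the pairs $(i,v_i)$ and then the pairs $(i,w_i)$. Then
$$F_p=2k+(2^p-2)\operatorname{agr}(v,w)\le4k,$$
where $\operatorname{agr}$ counts agreeing positions. Fix the coins so that the error over uniform $v,w$ is at most $\delta$. At least half of the codewords then have error at most $2\delta$.

Suppose two of them, $v$ and $v'$, lead to the same state. Then
$$|\operatorname{agr}(v,w)-\operatorname{agr}(v',w)|\le 8\epsilon k/|2^p-2|$$
except with probability $4\delta$. But this difference is a sum of at least $k/4$ independent signs. It exceeds that bound with probability $\Omega(e^{-O(\epsilon^2k)})$, which is greater than $4\delta$. This is a contradiction, so $s=\Omega(k)$.

For the second term, each item acts on the states by a $2^s\times2^s$ stochastic matrix. By Carathéodory's theorem, the average of these matrices is a convex combination of at most $D=4^s+1$ of them. Let $P$ be the corresponding distribution on items.

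Draw $n$ independent samples, either uniformly or from $P$. Both streams are randomly ordered, and they give the same output distribution. The uniform stream has $F_p=\Theta(n)$ with probability $0.99$. The other has $F_p\ge n^pD^{1-p}$ if $p>1$, and $F_p\le n^pD^{1-p}$ if $p<1$. Hence $D=\Omega(n)$. ∎

Chakrabarti, Cormode and McGregor [CCM16] proved that $\Omega(\epsilon^{-2})$ bits are needed in random order as well.

### 6.2 The Second Moment in Random Order

**Theorem 15.** *There is a constant $\epsilon_0>0$ such that, for $n^{-1/5}\le\epsilon\le\epsilon_0$, estimating $F_2$ to within $1\pm\epsilon$ with probability $2/3$ on random-order streams of length $n$ requires $\Omega(\epsilon^{-1}\log n)$ bits.*

Let $\mathcal U$ be uniform on $[n]$. Let $\mathcal U_{x,\ell}$ output $x$ with probability $1/\ell$ and a uniform item otherwise. Write $\operatorname{acc}(P)$ for an algorithm's acceptance probability on $n$ independent samples from $P$.

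**Lemma 16.** *For every $s$-bit algorithm there are numbers $v_\ell\ge0$, indexed by the powers of two $\ell\le n$, such that*
$$\sum_\ell\frac{\ell^2}{n}v_\ell=O(s),\qquad \mathbb E_x\operatorname{acc}(\mathcal U_{x,\ell})\le\operatorname{acc}(\mathcal U)+O\Big(v_\ell+\frac n{\ell^2}\Big).$$

**Proof.** Run the algorithm on uniform samples $I_1,\dots,I_n$, with states $S_0,\dots,S_n$. Let $x$ be independent and uniform. Let $\mathcal F_t$ be generated by $x$, $I_{\le t}$ and $S_{\le t}$. Put
$$w_i=n\mathbf 1[I_i=x],\qquad a_{i,t}=\big|\mathbb E[w_i\mid\mathcal F_{i-1},S_t]-1\big|\quad(1\le i\le t),$$
and $a_{i,t}=0$ for $i\le0$. Let $\psi(y)=y^2$ for $|y|\le1$, and $\psi(y)=2|y|-1$ otherwise.

*Step 1: adding the scales.* For $w\ge0$, we have $|w-1|\ln(1+|w-1|)=O(w\ln w-w+1)$. So the chain rule for mutual information gives
$$\sum_i\mathbb E\,a_{i,t}\ln(1+a_{i,t})=O\Big(\sum_i\mathrm I(I_i;S_t\mid I_{<i},S_{<i})\Big)=O(s).$$
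Let $\bar a_\ell=\ell^{-1}\sum_{t-\ell<i\le t}a_{i,t}$ and $e_{t,\ell}=\mathbb E\psi(\bar a_\ell)$. Considering the largest $\ell$ with $\bar a_\ell>y$ shows that
$$\sum_{\ell:\,\bar a_\ell>y}\ell\le\frac4y\sum_ia_{i,t}\mathbf 1[a_{i,t}>y/2].$$
Multiply by $\psi'(y)$, integrate over $y>0$ and take expectations. This gives $\sum_\ell\ell e_{t,\ell}=O(s)$. So $v_\ell=\ell^{-1}\sum_te_{t,\ell}$ satisfies the first claim.

*Step 2: a truncated likelihood ratio.* Fix $\ell$, and drop it from subscripts. Choose a residue class modulo $\ell$ on which $\sum e_t\le v$, and call its members *checkpoints*. Define $r_0=1$, $\tilde r_t=\min\{r_t,4\}$, and
$$r'_t=\mathbb E\big[(1-1/\ell)r_{t-1}+\tilde r_{t-1}w_t/\ell\;\big|\;x,S_t\big].$$
Set $r_t=\min\{r_t',2\}$ at checkpoints and $r_t=r'_t$ elsewhere.

Without the two truncations, this recursion computes the likelihood ratio of $S_t$ under $\mathcal U_{x,\ell}$. So $r_n$ lies between $0$ and that ratio. If $\chi\in[0,1]$ is the acceptance probability given $S_n$, then
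$$\mathbb E_x\operatorname{acc}(\mathcal U_{x,\ell})\le\mathbb E[r_n\chi]+(1-\mathbb Er_n).\tag{4}$$

Let $t_0$ be the last checkpoint before $t$, or $0$ if there is none. Define
$$\zeta_t=\mathbb E\Big[\frac1\ell\sum_{t_0<i\le t}\tilde r_{i-1}(w_i-1)\;\Big|\;\mathcal F_{t_0},S_t\Big].$$
Then $\mathbb E[\zeta_t\mid\mathcal F_{t_0}]=0$. Since $\tilde r_{i-1}\in[0,4]$ is $\mathcal F_{i-1}$-measurable, Jensen's inequality gives $\mathbb E\psi(\zeta_t)\le16e_t$. By the Markov property,
$$r_t'=\mathbb E\Big[r_{t_0}+\zeta_t-\frac1\ell\sum_{t_0<i\le t}(r_{i-1}-4)_+\;\Big|\;x,S_t\Big].\tag{5}$$
As $r_{t_0}\le2$, we get $\mathbb E(r_t-4)_+\le\mathbb E(\zeta_t-2)_+\le16e_t$. So the subtracted terms in (5) have total expectation at most $16v$ over the whole stream.

The function $\psi$ is convex and $2$-Lipschitz, and satisfies $\psi(y+y')\le\psi(y)+\psi'(y)y'+4\psi(y')$. Thus (5) gives
$$\mathbb E\psi(r'_t-1)\le\mathbb E\psi(r_{t_0}-1)+64e_t+\frac2\ell\sum_{t_0<i\le t}\mathbb E(r_{i-1}-4)_+.$$
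At a checkpoint, $\psi(r'_t-1)=\psi(r_t-1)+2(r'_t-r_t)$. Summing over blocks shows that the checkpoints remove $O(v)$ expected mass, and that $\mathbb E\psi(r_t-1)=O(v+e_t)$. Therefore
$$1-\mathbb Er_n=O(v),\qquad\sum_t\mathbb E(\tilde r_t-1)^2=O(nv).$$

*Step 3: averaging over $x$.* Unroll the recursion and drop all subtracted terms. This gives
$$\mathbb E[r_n\chi]\le\mathbb E\chi+\frac1\ell\,\mathbb E\Big[\chi\sum_i\tilde r_{i-1}(w_i-1)\Big].$$
Regard $\tilde r_{i-1}$ as a function of $x$. Averaging over $x$ turns the $i$-th summand into $\tilde r_{i-1}(I_i)-\mathbb E_x\tilde r_{i-1}(x)$. These are martingale differences of total variance $O(nv)$. By Cauchy–Schwarz, the last term is $O(\sqrt{nv}/\ell)=O(v+n/\ell^2)$. Substitute into (4). ∎

**Proof of Theorem 15.** Accept when the estimate exceeds $(2+10\epsilon)n$. A stream of independent samples from any $P$ is randomly ordered. It satisfies
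$$\mathbb EF_2=n+n(n-1)\|P\|_2^2,\qquad\operatorname{Var}F_2=O(n^2\|P\|_2^2+n^3\|P\|_3^3)=O\big((\mathbb EF_2)^{3/2}\big).$$
So $F_2=(1\pm o(\epsilon))\mathbb EF_2$ with probability $1-o(1)$. In particular, $\operatorname{acc}(\mathcal U)\le1/3+o(1)$.

We build $P=(1-\beta)\mathcal U+\mu$ greedily, where $\mu\ge0$ has mass $\beta$ and is initially zero. Given $P$, modify the algorithm so that it replaces each input, with probability $\beta$, by a sample from $\mu/\beta$. Apply Lemma 16 to this algorithm.

Among the $\Omega(\log n)$ powers of two in $[n^{2/3},n]$, some $\ell$ has $v_\ell=O(s/\log n)\cdot n/\ell^2$. So for some $x$, replacing $P$ by $(1-\beta)\mathcal U_{x,\ell}+\mu$ raises the acceptance probability by at most
$$O(1+s/\log n)\cdot n/\ell^2.$$

Repeat until the chosen values satisfy $\sum n/\ell^2\ge100\epsilon$. Each term is at most $\epsilon$, so $\beta\le\sum1/\ell\le\sum n/\ell^2\le101\epsilon$. For small $\epsilon_0$,
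$$n\|P\|_2^2=1-\beta^2+n\|\mu\|_2^2\ge1-\beta^2+100\epsilon(1-\beta)^2\ge1+50\epsilon.$$
Hence $\operatorname{acc}(P)\ge2/3-o(1)$. It follows that $\epsilon(1+s/\log n)=\Omega(1)$, which proves the theorem. ∎

## A Proofs

**Proof of Lemma 3.** (1) For $y\ge1$ and $f_x\le\Lambda$, the two sides of (1) differ by at most $1/R$. Now use $\mathbb E\phi(z_x)=\int_1^2\Pr[z_x\ge y]\,dy$.

(2) For $y\le1$, the count $Q_y=\#\{x:z_x\ge y\}$ is a sum of $\kappa$-wise independent indicators with mean at most $y^{-p}$. Its $\kappa$-th central moment is therefore $O(y^{-p\kappa/2})$. Thus
$$\Pr[Q_y>Hy^{-p}/4]=O(H^{-\kappa}y^{p\kappa/2}).$$
Sum over $y=1,1/2,1/4,\dots$, and use monotonicity between these values. For the second claim, use $Y\le Q_1$ and $\mathbb EQ_1^\kappa=O(1)$.

(3) The difference $Y(f)-Y(f')$ is a sum of pairwise independent terms. The term for $x$ lies between $0$ and $\min\{1,X_x(f_x-f'_x)/\Lambda\}$. By (1) and $p<2$, its second moment is $O(((f_x-f'_x)/\Lambda)^p)$. So the variance of the sum is $O(\eta^p)$. By part 1 and the triangle inequality for $\|\cdot\|_p$, its mean is $O(\eta+n/R)$. ∎
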